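# The Schur–Horn problem for subalgebras of II₁ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be the conditional expectation from a II₁ factor $M$ onto a subalgebra $N$. We study which spectra $E(y)$ can have when the spectrum of $y$ is prescribed. For a subfactor of finite index, the closure of the set of possible pairs of spectra is convex. For extremal subfactors it depends only on the index, and at integer index it is given by Horn's inequalities. At uniformly infinite index the answer is exactly Hardy–Littlewood–Pólya majorization, with no closure. We also prove the multivariable carpenter conjecture of Massey and Ravichandran, and an exact form of Popa's orthogonalization theorem for finite sets.

## 1. Introduction

Throughout, $M$ is a II₁ factor with trace $\tau$, $N\subset M$ is a unital von Neumann subalgebra, and $E:M\to N$ is the trace-preserving conditional expectation. The spectral scale $\lambda(y)$ of a self-adjoint $y$ is the nonincreasing function on $(0,1)$ with the same distribution as $y$. Majorization $x\prec y$ means that $\tau(\varphi(x))\le\tau(\varphi(y))$ for all convex $\varphi$. The same definition applies to commuting self-adjoint tuples.

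Alberti and Uhlmann [AU] asked for a theory of majorization in von Neumann algebras. Huang and Sukochev [HS], extending work of Hiai, showed that self-adjoint $x,y\in L^1(M)$ satisfy $x\prec y$ if and only if $x=\Phi(y)$ for some doubly stochastic map $\Phi$. For matrices the Schur–Horn theorem is much sharper: one needs only a unitary conjugation followed by a fixed conditional expectation. The corresponding problem here is to describe $\{E(uyu^*):u\in\mathcal U(M)\}$.

### Previously known results

* **Masas.** Ravichandran [Ra] proved the Schur–Horn theorem for bounded $y$, as conjectured by Arveson and Kadison. For commuting tuples, Massey and Ravichandran [MR] proved an approximate theorem, and an exact one when both tuples have finite spectrum. They showed that the exact statement fails in general, and conjectured it for tuples of projections. Wen, Fang and Yao [WFY] showed that any finite set can be given scalar diagonals.
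* **Finite index.** Popa [P1], [P4, §3] posed the problem of describing the expectations of projections. He determined the scalar ones, apart from a middle interval at index above 4. Cáceres [C] recently filled in that interval for extremal subfactors, so the set of these scalars depends only on the index.
* **Infinite index.** Popa [P4] showed that a separable subalgebra can be conjugated to be orthogonal to $N$ in the ultrapower. The recent paper [Car] shows that every positive contraction in a subfactor of uniformly infinite index is the expectation of a projection.
* **Sums.** Horn's inequalities hold in every finite factor [BCDLT].

### New results

For a II₁ subfactor $N\subset M$ put
$$K(N\subset M)=\Big\{(\lambda(x),\lambda(y)) : x\in N_h,\ y\in M_h,\ \inf_{u\in\mathcal U(M)}\|E(uyu^*)-x\|_1=0\Big\}.$$
In a II₁ factor, the $L^1$-distance between two self-adjoint unitary orbits is the $L^1$-distance between their spectral scales. Hence the condition above depends only on $\lambda(x)$ and $\lambda(y)$. Moreover, $K(N\subset M)$ is the $L^1$-closure, among pairs of bounded functions, of $\{(\lambda(E(y)),\lambda(y)):y\in M_h\}$.

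A subfactor of index $d<\infty$ is *extremal* if its Jones projection satisfies $E_{M'\cap M_1}(e_1)=1/d$. Irreducible subfactors of finite index are extremal.

**Theorem A.** *If $d=[M:N]<\infty$, then $K(N\subset M)$ is a convex cone, cut out by the linear inequalities of Theorem 4.1. If the subfactor is extremal, these inequalities depend only on $d$. Thus $K(N\subset M)=K_d$ is the same for all extremal subfactors of index $d$.*

For $I=\{i_1<\dots<i_r\}\subset\{1,\dots,n\}$, let $s_I$ be the Schur function of the partition $(i_r-r,\dots,i_1-1)$, and let $\omega(I)=\bigcup_{i\in I}(\frac{i-1}n,\frac in)$. A *Horn tuple* consists of $r$-subsets $(I_1,\dots,I_d;J)$ such that $s_J$ occurs in $s_{I_1}\cdots s_{I_d}$.

**Theorem B.** *Let $d$ be a positive integer, and let $f,g\geq0$ be bounded and nonincreasing. Put $f^{(d)}(t)=f(dt)$ for $t<1/d$ and $f^{(d)}(t)=0$ otherwise. Then $(f,g)\in K_d$ if and only if $\int f=\int g$ and*
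$$\int_{\omega(J)}g\ \le\ \sum_{i=1}^d\int_{\omega(I_i)}f^{(d)}\qquad\text{for all }n\text{ and all Horn tuples.}$$

Positivity is no restriction, since a constant can be added to both functions.

Say that $N$ has *uniformly infinite index* if there is a net of unitaries $w_\alpha\in M$ with $\|E(aw_\alpha b)\|_2\to0$ for all $a,b\in M$. This is Popa's condition $M\not\prec_MN$. It holds for abelian subalgebras and for irreducible subfactors of infinite index [P4]. It passes to corners $qNq\subset qMq$ with $q\in N$.

**Theorem C.** *Let $N$ have uniformly infinite index, and let $x\in L^1(N)_h$ and $y\in L^1(M)_h$. Then $x\prec y$ if and only if $x=E(y')$ for some $y'$ with the same distribution as $y$.*

**Theorem D.** *Let $N$ have uniformly infinite index.*

1. *For every finite set $F\subset M$ there is a unitary $u\in M$ with $E(uyu^*)=\tau(y)1$ for all $y\in F$.*
2. *Let $x\in N_h^k$ and $y\in M_h^k$ be commuting tuples. Suppose either that $x\prec y$ and $y$ has purely atomic joint distribution, or that $x\prec(1-\varepsilon)y+\varepsilon\tau(y)$ for some $\varepsilon\in(0,1)$. Then $x=E(y')$ for a commuting tuple $y'$ with the same joint distribution as $y$.*
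3. *For all commuting positive contractions $a_1,\dots,a_k\in N$ there are commuting projections $p_1,\dots,p_k\in M$ with $E(p_i)=a_i$.*

For masas, (3) is the conjecture of [MR, §1]. Part (1) solves Popa's orthogonalization problem [P4, §§3.2, 3.4] for finite-dimensional algebras at uniformly infinite index. Theorems A and C together cover every irreducible subfactor.

At finite index we determine the closure only. We do not prove that every point of $K_d$ is attained in $M$ itself, so Theorem A does not subsume the exact scalar result of [C].

### Method

Theorem A is an analogue of Kirwan's convexity theorem. We translate solvability into a lower bound for a functional of Kempf–Ness type [KN]. An analytic disc, used as in Kiselman's minimum principle [Ki], transfers this bound from an arbitrary solution to a unitary in free position. For that unitary the functional is determined by the Temperley–Lieb relations. Theorems C and D come from a separate second-variation argument.

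## 2. Determinant functionals

Let $Q$ be a von Neumann algebra with a faithful normal tracial state $\tau$. For a projection $p$ and $a\ge0$ put
$$\ell_p(a)=\tau(\log(pap))\in[-\infty,\infty),$$
where the logarithm is taken in $pQp$. This is increasing in $a$.

For $B\in pQp$ put $\delta_p(B)=\ell_p(B^*B)$. We use two standard facts: $\delta_p(BB')=\delta_p(B)+\delta_p(B')$ [FK], and $\delta_p(B(z))$ is subharmonic when $B(z)$ is holomorphic [Br].

For invertible $G$, let $G\cdot p$ be the range projection of $Gp$. It has the same trace as $p$. For positive invertible $a$ we have
$$\tau(p\log a)\le\ell_p(a)\le\tau(p(a-1)),\tag{2.1}$$
$$\ell_p(G^*aG)=\ell_{G\cdot p}(a)+\ell_p(G^*G),\tag{2.2}$$
$$|\ell_q(a)-\ell_p(a)|\le\tau(q-p)\,\|\log a\|\qquad(p\le q).\tag{2.3}$$
Here (2.1) follows from operator concavity of the logarithm and $\log s\le s-1$. For (2.2), use the polar decomposition of $Gp$ and multiplicativity. The difference in (2.3) is the log-determinant of a Schur complement in $qaq$, whose spectrum lies in $[\|a^{-1}\|^{-1},\|a\|]$.

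Write a self-adjoint $y\in Q$ as $y=c+\int_c^\infty p_r\,dr$, where $c=\min\operatorname{sp}(y)$ and $p_r=1_{(r,\infty)}(y)$. Define
$$b_y(a)=c\,\tau(\log a)+\int_c^\infty\ell_{p_r}(a)\,dr,\qquad G\cdot y=c+\int_c^\infty G\cdot p_r\,dr .$$
Then $G\cdot y$ has the same distribution as $y$. Integrating (2.1) and (2.2) gives
$$b_y(a)\ge\tau(y\log a),\tag{2.4}$$
$$b_y(e^k)\le\tau(yk)+2\|y\|\|k\|^2\qquad(k=k^*,\ \|k\|\le1),\tag{2.5}$$
$$b_y(G^*aG)=b_{G\cdot y}(a)+b_y(G^*G).\tag{2.6}$$
In particular $b_y(w^*aw)=b_{wyw^*}(a)$ for unitary $w$. The function $b_y$ is $\|\cdot\|_2$-continuous on each set $\{a:\|\log a\|\le C\}$.

## 3. Generic unitaries

In Sections 3–5, $N\subset M$ is a subfactor of index $d<\infty$. Let $N\subset M\subset M_1\subset\cdots$ be the Jones tower [J], with Jones projections $e_1,e_2,\dots$ and enveloping II₁ factor $M_\infty$. Put $C=M'\cap M_\infty$. Recall that $e_i$ commutes with $N$ for $i\geq1$, and that $e_i\in C$ for $i\ge2$. The expectation $E_C$ is invariant under conjugation by $\mathcal U(M)$, and it maps $M_k$ onto the finite-dimensional algebra $M'\cap M_k$.

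We work in the ultrapower $M_\infty^\omega$, and we also write $E$ for the expectation $M^\omega\to N^\omega$. Fix a trace-preserving copy $A=L^\infty(0,1)\subset N$. Let $\mathcal D$ be the smallest $E_C$-invariant $*$-algebra containing $A$ and all the $e_i$.

For a unitary $v\in M^\omega$, consider words
$$x_0v^{\epsilon_1}x_1\cdots v^{\epsilon_m}x_m\qquad(m\ge1,\ \epsilon_i=\pm1,\ x_i\in M_\infty).$$
Call such a word *reduced* if $E_C(x_i)=0$ whenever $0<i<m$ and $\epsilon_i\ne\epsilon_{i+1}$. Call $v$ *generic* if every reduced word with coefficients in $\mathcal D$ has trace zero. Since $E_C=\tau$ on $A$, the algebras $A$ and $v^*Av$ are then free.

**Lemma 3.1.** *For each $w\in\mathcal U(M)$ there is $u\in\mathcal U(M^\omega)$ such that $w'u$ is generic for every unitary $w'\in W^*(A,w)$.*

*Proof.* We use the following case of Popa's free independence theorem [P3]. Suppose that $M\not\prec_{M_\infty}C$, and let $X\subset M_\infty\cap\ker E_C$ be a $\|\cdot\|_2$-separable subspace. Then there is a Haar unitary $u\in M^\omega$ such that every alternating product of elements of $X$ and nonzero powers of $u$ has trace zero.

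The hypothesis holds here. If unitaries $m_n\in M$ tend weakly to $0$ and $a,b\in M_k$, then $E_C(am_nb)\to0$, because $M'\cap M_k$ is finite-dimensional. By density, $\|E_C(am_nb)\|_2\to0$ for all $a,b\in M_\infty$.

Choose an $E_C$-invariant von Neumann algebra $P\subset M_\infty$ with separable predual that contains $\mathcal D$ and $w$. Apply the theorem with $X=P\cap\ker E_C$. Since $E_C(w'^*xw')=E_C(x)$, a reduced word in $w'u$ over $\mathcal D$ is a reduced word in $u$ over $P$.

In such a word, split each coefficient as $(x-E_Cx)+E_Cx$ and expand. Coefficients in $C$ commute with $u$ and can be absorbed into neighbouring coefficients. Powers of $u$ then merge without cancellation, because the word is reduced. Each resulting term is either an alternating product as above or has the form $cu^n$ with $c\in C$ and $n\ne0$. In the latter case the trace is $\tau(c)\tau(u^n)=0$. ∎

Let $M(v)$ be the smallest $E$-invariant von Neumann subalgebra of $M^\omega$ containing $A$ and $v$, and let $N(v)=E(M(v))$. This inclusion is closely related to Popa's universal construction [P2].

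**Lemma 3.2.** *Let $v$ and $\tilde v$ be generic, either for the same inclusion or for two extremal inclusions of the same index. Then there is a trace-preserving isomorphism $M(v)\to\tilde M(\tilde v)$ that is the identity on $A$, sends $v$ to $\tilde v$, and intertwines the expectations.*

*Proof.* We first show that in the extremal case $(\mathcal D,\tau,E_C)$ depends only on $d$. Let $\mathcal T=\operatorname{alg}(1,e_1,e_2,\dots)$ and $\mathcal T'=\operatorname{alg}(1,e_2,e_3,\dots)$. By [J], the trace on $\mathcal T$ is determined by $d$, and $\mathcal T=\mathcal T'+\operatorname{span}\mathcal T'e_1\mathcal T'$. Averaging over $\mathcal U(N)$ and using extremality gives
$$E_C(ac)=\tau(a)c,\qquad E_C(ace_1c')=d^{-1}\tau(a)cc'\qquad(a\in A;\ c,c'\in\mathcal T').$$
Thus $\mathcal D=\operatorname{span}A\mathcal T$, and both $E_C$ and $\tau=\tau\circ E_C$ on it are determined by $d$.

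Now consider any word in $v^{\pm1}$ and $\mathcal D$. Wherever $\epsilon_i\neq\epsilon_{i+1}$, split $x_i=(x_i-E_Cx_i)+E_Cx_i$. The second summand commutes with $v$, so it produces a shorter word. By induction the word is a sum of reduced words and an element of $\mathcal D$. Its trace is therefore determined by $(\mathcal D,\tau,E_C)$. In both cases of the lemma we obtain a trace-preserving isomorphism
$$\theta:W^*(v,\mathcal D)\to W^*(\tilde v,\tilde{\mathcal D})$$
that matches $v$, $A$ and the $e_i$ with their counterparts.

It remains to recover $E$. For $z\in M^\omega$, the Jones relations give
$$d^{\,j}\,e_j\cdots e_1\,z\,e_1\cdots e_j=d\,e_jE(z).$$
The elements $de_j-1$ are bounded and pairwise orthogonal in $L^2$. Hence, in $\|\cdot\|_2$,
$$E(z)=\lim_{n\to\infty}\frac1n\sum_{j=1}^nd^{\,j}\,e_j\cdots e_1\,z\,e_1\cdots e_j .\tag{3.1}$$
The set $\{z\in W^*(v,\mathcal D)\cap M^\omega:\theta(z)\in\tilde M^\omega\}$ is a von Neumann algebra containing $A$ and $v$. By (3.1) it is $E$-invariant, and $\theta E=\tilde E\theta$ on it. So it contains $M(v)$. By symmetry, $\theta$ maps $M(v)$ onto $\tilde M(\tilde v)$. ∎

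## 4. Convexity and universality

Fix a generic $v$. Let $f,g$ be bounded nonincreasing functions, viewed as elements of $A$, and put $\operatorname{osc}g=g(0+)-g(1-)$. For positive invertible $a\in N(v)$ define
$$\Psi_{f,g}(a)=b_g(v^*av)+b_{-f}(a).$$
Let $p_t=1_{(0,t)}\in A$. By (2.3), the functions $\varphi_a(t)=\ell_{p_t}(v^*av)$ and $\psi_a(t)=\ell_{1-p_t}(a)$ are Lipschitz. Fubini's theorem gives
$$\Psi_{f,g}(a)=\int_0^1g\,\varphi_a'+\int_0^1f\,\psi_a' .\tag{4.1}$$
So $\Psi_{f,g}(a)$ is linear and $L^1$-continuous in $(f,g)$.

**Theorem 4.1.** *The following are equivalent.*

1. *$(f,g)\in K(N\subset M)$.*
2. *$\Psi_{f,g}(a)\ge-(\log2)\operatorname{osc}g$ for every positive invertible $a\in N(v)$.*
3. *$\Psi_{f,g}$ is bounded below.*

Theorem A follows at once. The inequalities in (2) are linear by (4.1), and by Lemma 3.2 they are the same for all extremal inclusions of index $d$.

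The implication (2)⇒(3) is trivial.

*Proof of (3)⇒(1).* Choose an invertible $G\in N(v)$ with $\Psi_{f,g}(G^*G)\le\inf\Psi_{f,g}+\varepsilon$. Put
$$y=G\cdot(vgv^*),\qquad x=-\big(G\cdot(-f)\big),\qquad h=E(y)-x\in N(v).$$
Then $\lambda(y)=g$, $\lambda(x)=f$, and $\|h\|\le c:=\|f\|_\infty+\|g\|_\infty$. For $s>0$ with $sc\leq1$, (2.6) and (2.5) give
$$-\varepsilon\le\Psi_{f,g}(G^*e^{-sh}G)-\Psi_{f,g}(G^*G)=b_y(e^{-sh})+b_{-x}(e^{-sh})\le-s\|h\|_2^2+2c^3s^2 .$$
Taking $s=\sqrt\varepsilon$ gives $\|h\|_2^2\le(1+2c^3)\sqrt\varepsilon$ for small $\varepsilon$.

Represent $x$ and $y$ by bounded self-adjoint sequences in $N$ and $M$. Their spectral scales converge to $f$ and $g$ in $L^1$ along $\omega$. Letting $\varepsilon\to0$ proves (1). ∎

*Proof of (1)⇒(2).* It suffices to prove that, for every $w\in\mathcal U(M)$,
$$\Psi_{f,g}(a)\ \ge\ -\|E(wgw^*)-f\|_1\,\|\log a\|-(\log2)\operatorname{osc}g.\tag{4.2}$$
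By continuity, we may assume that $g$ is constant on each interval $(\frac{j-1}n,\frac jn)$ for some $n$. By Kaplansky's density theorem, we may assume that $a$ is obtained from $A$ and $v$ by finitely many $*$-algebra operations and applications of $E$.

*Step 1: the disc.* Choose $u$ for $w$ as in Lemma 3.1, and put
$$D(z)=\sum_{j=1}^nz^j\,(p_{j/n}-p_{(j-1)/n}).$$
For $|z|=1$ the unitary $wD(z)u$ is generic. Lemma 3.2 gives a trace-preserving embedding $\pi_z:M(v)\to M^\omega$ that commutes with $E$, fixes $A$, and sends $v$ to $wD(z)u$. By our choice of $a$, the function $z\mapsto\pi_z(a)$ is a trigonometric polynomial with coefficients in $N^\omega$. It is bounded below by $\|a^{-1}\|^{-1}$.

By the operator Fejér–Riesz theorem [Ro], there is a polynomial $G(z)$, invertible for $|z|\le1$, such that
$$G(z)^*G(z)=\pi_z(a)\qquad(|z|=1).$$
It is unique if we require $G(0)>0$. Conjugating by unitaries of the commutant of $N^\omega$ therefore shows that its coefficients lie in $N^\omega$.

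Put $a_0=G(0)^*G(0)\in N^\omega$. The maximum principle for $G$ and $G^{-1}$ gives $\|\log a_0\|\le\|\log a\|$. Put $B(z)=G(z)wD(z)u$. Applying $\pi_z$ to the definition of $\Psi_{f,g}$ gives
$$\Psi_{f,g}(a)=b_g\big(B(z)^*B(z)\big)+b_{-f}\big(G(z)^*G(z)\big)\qquad(|z|=1).\tag{4.3}$$
We shall average this identity over the circle. Write $\int_{\mathbb T}$ for that average.

*Step 2: the second term.* Let $q$ be a projection, and take the polar decomposition $G(0)q=V|G(0)q|$. Then $\ell_q(G(z)^*G(z))\ge\delta_q(V^*G(z)q)$, with equality at $z=0$. Subharmonicity gives
$$\int_{\mathbb T}\ell_q(G^*G)\ge\ell_q(a_0).$$
For $q=1$ equality holds, since $\delta_1(G)=-\delta_1(G^{-1})$ is harmonic. Consequently
$$\int_{\mathbb T}b_{-f}(G^*G)\ge b_{-f}(a_0).\tag{4.4}$$

*Step 3: the first term.* Let $p=p_{k/n}$ with $0<k<n$. We claim that
$$\int_{\mathbb T}\ell_p(B^*B)\ \ge\ \ell_p(w^*a_0w)+\ell_p(u^*pu).\tag{4.5}$$
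Take the polar decomposition $G(0)wp=V|G(0)wp|$, and put $X(z)=V^*G(z)w$. Then $X(z)p$ is invertible in $pM^\omega p$ for $z$ near $0$. For such $z\neq0$,
$$V^*B(z)p=\big(X(z)p\big)\big(D(z)p\big)\,Y(z),$$
where
$$Y(z)=pup+\big(D(z)p\big)^{-1}\big(X(z)p\big)^{-1}X(z)(1-p)D(z)\,up .$$
Now $\|(D(z)p)^{-1}\|=|z|^{-k}$ and $\|(1-p)D(z)\|=|z|^{k+1}$. So $Y$ extends holomorphically to $0$, with $Y(0)=pup$.

We have $\delta_p(D(z)p)=\kappa\log|z|$ for a constant $\kappa$. The function
$$s(z)=\delta_p(V^*B(z)p)-\kappa\log|z|$$
is subharmonic for $z\ne0$. Near $0$ it equals $\delta_p(X(z)p)+\delta_p(Y(z))$. It therefore extends subharmonically across $0$, with
$$s(0)=\ell_p(w^*a_0w)+\ell_p(u^*pu).$$
On the circle, $s\le\ell_p(B^*B)$. The sub-mean-value inequality proves (4.5).

The projections $p$ and $u^*pu$ are free and have the same trace $t=k/n$. By [VDN], the spectral measure of $pu^*pup\in pM^\omega p$ with respect to $\tau$ consists of a possible atom at $1$ and the density
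$$\frac{\sqrt{r\,(4t(1-t)-r)_+}}{2\pi r(1-r)}\ \le\ \frac1{2\pi\sqrt{r(1-r)}}\qquad(0<r<1).$$
Integrating $\log r$ gives $\ell_p(u^*pu)\ge-\log2$.

Finally, $b_g=g(1-)\,\ell_1+\sum_{k=1}^{n-1}m_k\ell_{p_{k/n}}$, where the jumps $m_k\ge0$ sum to $\operatorname{osc}g$. By (4.5) and the equality in Step 2,
$$\int_{\mathbb T}b_g(B^*B)\ge b_{wgw^*}(a_0)-(\log2)\operatorname{osc}g.\tag{4.6}$$

*Step 4: conclusion.* Since $\log a_0\in N^\omega$, inequality (2.4) gives
$$b_{wgw^*}(a_0)+b_{-f}(a_0)\ge\tau\big((E(wgw^*)-f)\log a_0\big)\ge-\|E(wgw^*)-f\|_1\|\log a\|.$$
Together with (4.3), (4.4) and (4.6), this proves (4.2). ∎

**Remark.** Extremality cannot be dropped from the universality statement. At index $d>4$, the pair $(\frac12,1_{(0,1/2)})$ lies in $K_d$ by [C]. For a locally trivial subfactor of that index, the pair does not lie in $K(N\subset M)$, by [P1] applied to the ultrapower.

## 5. Integer index: proof of Theorem B

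By Theorem A we may use any extremal inclusion of index $d$. Take
$$N=M_m(\mathbb C)\otimes\overline{\bigotimes}_{j\ge1}M_d(\mathbb C),\qquad M=N\rtimes_\alpha\mathbb Z/d .$$
Here $\alpha$ is trivial on $M_m(\mathbb C)$ and is conjugation by the cyclic shift on each $M_d(\mathbb C)$. The action is outer, so the inclusion is irreducible of index $d$ for every $m$.

*Necessity.* The conditions are closed, so it suffices to check them for $(f,g)=(\lambda(E(y)),\lambda(y))$ with $y\ge0$. In the regular representation $M\subset M_d(N)$, the diagonal entries of $y$ are $\alpha^{-i}(E(y))$. With $e_{ii}$ the diagonal matrix units,
$$y=\sum_{i=1}^dy^{1/2}e_{ii}y^{1/2}.$$
Each summand has the same spectral scale as $e_{ii}ye_{ii}$, namely $f^{(d)}$.

The integral Horn inequalities for two summands hold in every finite factor [BCDLT]. Those for $d$ summands follow by induction, because every constituent of $s_{I_1}\cdots s_{I_d}$ occurs in $s_{J'}s_{I_d}$ for some constituent $s_{J'}$ of $s_{I_1}\cdots s_{I_{d-1}}$.

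*Sufficiency.* Let $f_m\in\mathbb R^m$ and $g_m\in\mathbb R^{md}$ list the averages of $f$ and $g$ over consecutive intervals of length $1/m$ and $1/(md)$ respectively. The hypotheses with $n=md$ are the Horn conditions for these vectors. By Klyachko's theorem (see [Fu]), there are Hermitian $md\times md$ matrices $X_1,\dots,X_d$, each with spectrum $(f_m,0,\dots,0)$, whose sum has spectrum $g_m$.

Write $X_i=B_iB_i^*$, where $B_i$ is $md\times m$ and $B_i^*B_i=\operatorname{diag}(f_m)$. The block matrix $Y=(B_i^*B_j)_{i,j}$ has spectrum $g_m$, and all its diagonal blocks equal $\operatorname{diag}(f_m)$.

Let $\mathbb C^d$ be the diagonal of the first copy of $M_d(\mathbb C)$ in $N$. Then $M$ contains $(M_m(\mathbb C)\otimes\mathbb C^d)\rtimes\mathbb Z/d\cong M_{md}(\mathbb C)$, on which $E$ is compression to the diagonal blocks. So $(f_m,g_m)\in K_d$, viewed as a pair of step functions. Let $m\to\infty$. ∎

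## 6. Infinite index: a local theorem

From now on, $N$ has uniformly infinite index. The next theorem assumes no commutativity.

**Theorem 6.1.** *Let $y_1,\dots,y_k\in M_h$ satisfy $\tau(y_i)=0$, $\tau(y_iy_j)=\delta_{ij}$ and $\|y_i\|\le L$. Let $x_1,\dots,x_k\in N_h$ satisfy $\tau(x_i)=0$ and $\|x_i\|\le\theta:=1/(18k^2L)$. Then there is $u\in\mathcal U(M)$ with $E(uy_iu^*)=x_i$ for all $i$.*

Put $F(u)=\sum_i\|E(uy_iu^*)-x_i\|_2^2$. This is continuous on the complete metric space $(\mathcal U(M),\|\cdot\|_2)$. We need a form of the Borwein–Preiss variational principle [BP].

**Lemma 6.2.** *Given $u_0\in\mathcal U(M)$ and $\eta>0$, there are $v\in\mathcal U(M)$ and a contraction $w\in M$ such that $v$ minimizes $F(u)-2\eta\operatorname{Re}\tau(w^*u)$ over $\mathcal U(M)$, and $\|v-u_0\|_2^2\le2F(u_0)/\eta$.*

*Proof.* Inductively put $F_n(u)=F(u)+\eta\sum_{j=0}^n2^{-j-1}\|u-u_j\|_2^2$, and choose $u_{n+1}$ with
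$$F_n(u_{n+1})\le\min\{F_n(u_n),\ \inf F_n+8^{-n}\}.$$
For $n\geq1$,
$$F_n(u_{n+1})\le F_n(u_n)=F_{n-1}(u_n)\le F_{n-1}(u_{n+1})+8^{1-n}.$$
Hence $\eta2^{-n-1}\|u_{n+1}-u_n\|_2^2\le8^{1-n}$, and $u_n$ converges to some $v$.

The functions $F_n$ converge uniformly to
$$F_\infty(u)=F(u)+2\eta-2\eta\operatorname{Re}\tau(w^*u),\qquad w=\sum_{j\geq0}2^{-j-1}u_j .$$
So $v$ minimizes $F_\infty$, and $\frac\eta2\|v-u_0\|_2^2\le F_\infty(v)\le F(u_0)$. ∎

Let $L_a$ and $R_a$ denote left and right multiplication on $L^2(M)$. Put $D_a=L_a-R_a$, and let $e$ be the projection onto $L^2(N)$.

**Lemma 6.3.** *There is a state $\rho$ on $B(L^2(M))$ such that $\rho(L_aR_b)=\tau(a)\tau(b)$ for all $a,b\in M$, and $\rho(T^*eT)=0$ for all $T\in\operatorname{span}L_MR_M$.*

*Proof.* Any limit point of the vector states given by the net $(w_\alpha)$ has the second property. The states with this property form a weak\* compact convex set, invariant under conjugation by $L_u$ and $R_u$ for $u\in\mathcal U(M)$. By Dixmier's averaging theorem, this set contains states that satisfy the first property to any given accuracy on any given finite set. Compactness finishes the proof. ∎

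**Lemma 6.4.** *The unitary $v$ of Lemma 6.2 satisfies $\|E(vy_iv^*)-x_i\|\le6kL\eta$ for all $i$.*

*Proof.* Rename $vy_iv^*$ as $y_i$, and put
$$h_i=E(y_i)-x_i,\qquad m=\max_i\|h_i\|,\qquad\sigma^2=\sum_i\|h_i\|_2^2,\qquad S=\tfrac12\sum_i(h_iy_i+y_ih_i).$$
Note that $\tau(h_i)=0$.

For $\xi\in M_h$, expand the minimized function along $e^{is\xi}v$. The coefficient of $s^2$ is nonnegative, so
$$\sum_i\|E([\xi,y_i])\|_2^2-\sum_i\tau\big(h_i[\xi,[\xi,y_i]]\big)+\eta\|\xi\|_2^2\ge0 .$$
The left side is $\langle H\xi,\xi\rangle$, where
$$H=\sum_iD_{y_i}eD_{y_i}+\eta-L_S-R_S+\sum_i(L_{h_i}R_{y_i}+L_{y_i}R_{h_i}).$$
The operator $H$ is self-adjoint and commutes with $\xi\mapsto\xi^*$. Hence $H\ge0$ on all of $L^2(M)$.

Apply $\rho$ to $(L_aR_b)^*H(L_aR_b)$. The terms containing $e$ vanish. Since $a$ is arbitrary, every state $\phi=\tau(b^*b\,\cdot)$ satisfies the operator inequality
$$S+\phi(S)-\sum_i\big(\phi(y_i)h_i+\phi(h_i)y_i\big)\le\eta .$$
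Take $b^*b=1\mp y_j/L$ and apply $E$. We have
$$E(S)=\sum_ih_i^2+\tfrac12\sum_i(h_ix_i+x_ih_i)\ge-k\theta m,\qquad\tau(S)\ge\sigma^2-k\theta m .$$
With $Z_j=h_j+\sum_i\tau(h_iy_j)E(y_i)$, we obtain
$$\pm L^{-1}\big(Z_j-\tau(Sy_j)\big)\le\eta+2k\theta m-\sigma^2 .$$
Adding the two inequalities gives $\sigma^2\le\eta+2k\theta m$. Since $\tau(Z_j)=0$, they also give $\|Z_j\|\le2L(\eta+2k\theta m)$. Moreover,
$$|\tau(h_iy_j)|=|\tau(h_ih_j)+\tau(h_ix_j)|\le\sigma^2+\theta m\le\eta+3k\theta m .$$
By the definition of $Z_j$,
$$m\le2L(\eta+2k\theta m)+kL(\eta+3k\theta m)\le3kL\eta+9k^2L\theta m=3kL\eta+\tfrac m2 .\qquad∎$$

*Proof of Theorem 6.1.* Apply Lemma 6.2 repeatedly, with $\eta=4^{-n}$ at step $n$, each time starting from the previous minimizer. By Lemma 6.4, the resulting unitaries $v_n$ satisfy $F(v_n)=O(16^{-n})$. Hence
$$\|v_{n+1}-v_n\|_2^2\le2\cdot4^{n+1}F(v_n)=O(4^{-n}).$$
So $v_n$ converges to a unitary $u$ with $F(u)=0$. ∎

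**Corollary 6.5.** *Let $\nu$ be a probability measure on an affine subspace $W\subset\mathbb R^k$. Suppose that $\nu$ is supported in the ball of radius $r$ about $0$ and has variance at least $\kappa>0$ in every unit direction parallel to $W$. Let $q\in N$ be a nonzero projection. Let $x$ be a commuting self-adjoint tuple in $qNq$ whose joint spectrum lies in $W$ and has diameter at most $\kappa/(36k^2r)$. If $\tau(x)/\tau(q)$ is the mean of $\nu$, then $x=E(y)$ for a commuting tuple $y$ in $qMq$ with normalized distribution $\nu$.*

*Proof.* Choose any commuting tuple in $qMq$ with distribution $\nu$. Pass to affine coordinates on $W$ in which $\nu$ is centred and has identity covariance. In these coordinates $\|y_i\|\le2r/\sqrt\kappa$ and $\|x_i\|\le\sqrt\kappa/(36k^2r)$. Now apply Theorem 6.1 to $qNq\subset qMq$. ∎

## 7. Proofs of Theorems C and D

Write $\mu_x$ for the distribution of $x$. By Strassen's theorem [St], $x\prec y$ implies that there is a Borel family of probability measures $\nu_s$, with $\nu_s$ of mean $s$, such that $\int\nu_s\,d\mu_x(s)=\mu_y$.

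*Proof of Theorem D.* For (1), take an orthonormal basis of the real span of the centred real and imaginary parts of the elements of $F$. Apply Theorem 6.1 with $x=0$.

For (2), we first choose $(\nu_s)$ so that, off a null set, the affine hulls of their supports take only countably many values.

* If $\mu_y$ is atomic, any choice works, since each hull is spanned by at most $k+1$ atoms of $\mu_y$.
* In the other case, assume $\tau(y)=0$. Compose a Strassen kernel for $x\prec(1-\varepsilon)y$ with the kernel that sends $(1-\varepsilon)s$ to $(1-\varepsilon)\delta_s+\varepsilon\mu_y$. Then $\nu_s\ge\varepsilon\mu_y$, so all the hulls coincide.

Let $B_0$ be the set where $\nu_s$ is a point mass. Partition its complement, up to a null set, into countably many Borel sets $B_j$ with three properties: the hull is a fixed $W_j$; the variances along $W_j$ are at least some $\kappa_j>0$; and $B_j$ has diameter as small as Corollary 6.5 requires. Discard null sets and put $q_j=1_{B_j}(x)\in N$.

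The average of $\nu_s$ over $B_j$ still has variances at least $\kappa_j$ along $W_j$, and its mean is $\tau(xq_j)/\tau(q_j)$. Corollary 6.5 gives a commuting tuple $y^{(j)}$ in $q_jMq_j$ with this distribution and with $E(y^{(j)})=xq_j$. Then $y'=xq_0+\sum_{j\geq1}y^{(j)}$ has distribution $\mu_y$, and $E(y')=x$.

For (3), let $\nu_s$, for $s\in[0,1]^k$, be the product measure on $\{0,1\}^k$ with mean $s$. Let $y$ be a commuting tuple with distribution $\int\nu_s\,d\mu_a(s)$. By Jensen's inequality $a\prec y$, so (2) applies. The resulting tuple $y'$ consists of commuting projections. ∎

*Proof of Theorem C.* Since $E$ is doubly stochastic, $E(y')\prec y'$ by [HS].

Conversely, let $x\prec y$. Choose a masa $L^\infty(\Omega)$ of $N$ with $x\in L^1(\Omega)$, and write $\nu_\zeta=\nu_{x(\zeta)}$ for $\zeta\in\Omega$. We construct $y'$ as a direct sum over a partition of $\Omega$.

Where $\nu_\zeta$ is a point mass, take $y'=x$. On each remaining atom $q$ we have $qNq=\mathbb Cq$, so any element of $L^1(qMq)$ with distribution $\nu_\zeta$ will do. Let $\Omega'$ be the diffuse part that is left.

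A probability measure $\nu$ with mean $s$ that is not a point mass can be written as
$$\nu=\nu(\{s\})\delta_s+\frac1c\iint_{a<s<b}\big((b-s)\delta_a+(s-a)\delta_b\big)\,d\nu(a)\,d\nu(b),\qquad c=\int(b-s)_+\,d\nu(b).$$
Split the integral according to $\lfloor b-a\rfloor$, and add the atom at $s$ to the first nonzero piece. Each nonzero piece has bounded support, mean $s$ and positive variance.

Subdividing further according to the variance and the value of $x$, we obtain a countable measurable decomposition
$$\nu_\zeta=\sum_jg_j(\zeta)\,\nu_{j,\zeta},\qquad g_j\ge0,\quad\sum_jg_j=1\ \text{ on }\Omega'.$$
Wherever $g_j>0$, the probability measure $\nu_{j,\zeta}$ has support in $[-r_j,r_j]$, variance at least $\kappa_j>0$, and mean $x(\zeta)\in I_j$. Here $I_j$ is a closed interval of length at most $\kappa_j/(36r_j)$. Discard the indices with $\int g_j=0$.

We now replace the $g_j$ by projections, using the usual extreme point proof of Lyapunov's theorem. Consider all sequences $g_j'\geq0$ in $L^\infty(\Omega')$ such that $g_j'$ is supported in $\{x\in I_j\}$ and
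$$\sum_jg_j'\le1,\qquad\int g_j'=\int g_j,\qquad\int xg_j'=\int xg_j .$$
They form a nonempty convex set that is compact in the product weak\* topology. Comparing total masses shows that every member satisfies $\sum_jg_j'=1$.

An extreme point consists of projections $q_j$. Otherwise two coordinates would both exceed some $\varepsilon>0$ on a set of positive measure. We could then perturb them in opposite directions by a small nonzero function supported on that set and orthogonal to $1$ and $x$.

Apply Corollary 6.5 to $xq_j$ and the probability measure $\tau(q_j)^{-1}\int g_j(\zeta)\nu_{j,\zeta}\,d\zeta$. This gives $y_j\in q_jMq_j$ with that distribution and with $E(y_j)=xq_j$. The direct sum $y'$ of all the pieces has distribution $\mu_y$. It therefore converges in $L^1$, and $E(y')=x$. ∎
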